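\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
}

\def\CP{\mathbb{C}{\rm P}}
\def\C{\mathbb{C}}
\def\cO{\mathcal{O}}
\def\tr{{\rm tr}\,}
\def\vol{{\rm vol}}
\def\ch{{\rm ch}}
\def\MY{{\rm MY}}
\def\Id{{\rm Id}}
\def\dev{{\rm dev}}
\def\qed{\hfill$\square$\medskip}

\begin{document}

\title{Polyhedral K\"ahler Metrics and the Miyaoka--Yau Equality for klt Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Miyaoka--Yau inequality for every projective klt pair that carries
a K\"ahler--Einstein metric. The dimension, the singularities, the sign of the
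curvature and the cone angles in $(0,2\pi)$ are arbitrary. Equality holds
exactly when the metric has constant holomorphic sectional curvature. The
metric completion is then the variety itself, with a conical structure at each
point, and in the Ricci-flat case it is polyhedral K\"ahler. This extends
Panov's theorem on line arrangements in $\CP^2$. For hyperplane arrangements it
proves the conjecture of de Borbon and Panov in positive curvature, and in
negative curvature for all klt weights.
\end{abstract}

\tableofcontents

\section{Introduction and results}

We begin with the spaces and metrics under study. Throughout, $X$ is a normal
complex projective variety of dimension $n\ge2$, and $\Delta=\sum a_iD_i$ is a
divisor with real coefficients $0<a_i<1$ such that the pair $(X,\Delta)$ is
klt. We put
$$X^\circ=X_{\rm reg}\setminus{\rm supp}\,\Delta,\qquad
\Sigma={\rm Sing}\,X\cup{\rm Sing}({\rm supp}\,\Delta).$$
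A length metric on a compact space is {\it polyhedral} if the space is
isometric to a finite complex of Euclidean simplices. A {\it polyhedral
K\"ahler} ($PK$) metric on $(X,\Delta)$ is a polyhedral metric that induces the
topology of $X$, is flat K\"ahler on $X^\circ$, and near $D_i\setminus\Sigma$
is holomorphically isometric to the product of $\C^{n-1}$ and a $2$-cone of
angle $2\pi(1-a_i)$.

{\bf Known results.}
Panov [Pa, Theorem 1.12] considered weighted line arrangements in $\CP^2$ with
$K_X+\Delta\equiv0$. He proved a quadratic inequality for the weights and
showed that equality produces a $PK$ metric. De Borbon and Panov extended this
to hyperplane arrangements in $\CP^n$ [dBP2, dBP3, dBP4]. They conjectured in
[dBP2] that for $K_X+\Delta\not\equiv0$ the same equality produces a metric of
constant holomorphic sectional curvature. For reflection arrangements such
metrics were constructed in [CHL].

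Beyond arrangements, Miyaoka--Yau inequalities are known for surfaces [La], for
pairs with standard coefficients $1-\frac1m$ [GKPT, GT], and for normal
crossing divisors on manifolds [SW, Li, dB1]. Equality has been characterised
for standard coefficients [CGG, Da], where it forces the pair to be a quotient
of a space form by a discrete group. For general angles there is no such
quotient. The aim of this paper is to prove the inequality, and to
characterise equality, with no restriction on the singularities or the
coefficients of the pair.

\subsection{K\"ahler--Einstein metrics and Chern classes of a pair}

By a {\it log resolution} we mean a composition of blow-ups $\pi:W\to X$ which
is an isomorphism over $X\setminus\Sigma$, such that $J=\pi^{-1}(\Sigma)=\sum
J_k$ is a divisor, the proper transforms $\widetilde D_i$ are disjoint, and
$D=J+\sum\widetilde D_i$ has simple normal crossings. We write
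$$K_W+\sum a_i\widetilde D_i+\sum b_kJ_k=\pi^*(K_X+\Delta).$$
The klt condition says that $b_k<1$. The canonical sections of $\widetilde D_i$,
$J_k$ and $J$ are denoted by $s_i$, $s_k$ and $s_J$. We use
$dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $c_m(\omega)$ are the Chern
forms of a K\"ahler metric $\omega$.

\begin{definition}\label{KE}
A {\it K\"ahler--Einstein metric} on $(X,\Delta)$ is a positive current
$\omega=\omega_X+dd^c\varphi$, where $\omega_X$ is a K\"ahler form on $X$ and
$\varphi$ is bounded, with two properties. On $X^\circ$ it is a K\"ahler
metric with $c_1(\omega)=\lambda\omega$, $\lambda\in\mathbb R$. On $W$ its
volume form lies between two positive multiples of
$\prod|s_i|^{-2a_i}\prod|s_k|^{-2b_k}dV$, where $dV$ is a smooth volume form.
We denote the class of $\omega_X$ by $L$.
\end{definition}

Thus $c_1(X,\Delta):=-(K_X+\Delta)$ equals $\lambda L$. Such a metric exists if
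$K_X+\Delta$ is ample, and it exists in every K\"ahler class if
$K_X+\Delta\equiv0$; see [EGZ] and [BBEGZ, Appendix B].

Let $Z$ be a component of $\Sigma$ of codimension $2$. A {\it Koll\'ar
component over $Z$} is the exceptional prime divisor $\Gamma$ of a birational
map $X_\Gamma\to X$, defined over a neighbourhood of the generic point of $Z$
and invertible outside $Z$, such that $-\Gamma$ is relatively ample and
$(X_\Gamma,\Gamma+\Delta)$ is plt. Such divisors exist (see [LX]). Let
$A(\Gamma)$ be the log discrepancy of $\Gamma$ with respect to $(X,\Delta)$,
and define $\vol(\Gamma)$ by requiring that $-\Gamma^2$ push forward to
$\vol(\Gamma)[Z]$. The {\it local Euler number} along $Z$ is
$$\nu(Z)=\tfrac14\inf_\Gamma A(\Gamma)^2\,\vol(\Gamma).$$
This is modelled on the formula of Li and Xu [LX] for the normalized volume.
Its relation to Langer's local Euler number is discussed in [dBS, Li].

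\begin{definition}
Let $\nu$ be a constructible function on $X$ equal to $1$ on $X^\circ$, to
$1-a_i$ on $D_i\setminus\Sigma$, and to $\nu(Z)$ at the general point of each
$Z$. The class $c_2(X,\Delta)\in H_{2n-4}(X,\mathbb R)$ is the component of
dimension $n-2$ of the Chern--Schwartz--MacPherson class $c_{SM}(\nu)$ [Ma].
We put
$$\MY(X,\Delta)=2(n+1)\,c_2(X,\Delta)-n\,c_1(X,\Delta)^2 .$$
\end{definition}

The values of $\nu$ in codimension $3$ do not affect this class. For a surface,
$$c_2(X,\Delta)=\chi(X^\circ)+\sum_i(1-a_i)\chi(D_i\setminus\Sigma)
+\sum_{x\in\Sigma}\nu(x).$$

\subsection{The inequality and the case of equality}

For a K\"ahler--Einstein metric, the form
$(2(n+1)c_2(\omega)-nc_1(\omega)^2)\wedge\omega^{n-2}$ is a positive multiple
of $|R^0|^2\omega^n$. Here $R^0$ is the part of the curvature tensor whose
vanishing means that the holomorphic sectional curvature is constant [Ya].

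\begin{theorem}\label{energy}
Every K\"ahler--Einstein metric on $(X,\Delta)$ satisfies
$$\int_{X^\circ}\big(2(n+1)c_2(\omega)-nc_1(\omega)^2\big)\wedge\omega^{n-2}
\le\MY(X,\Delta)\cdot L^{n-2}.$$
In particular its curvature is square integrable.
\end{theorem}

Square integrability is listed as unknown in [dBP2], already for arrangements.

Let $M$ be $\CP^n$, $\C^n$ or the unit ball, according to the sign of
$\lambda$, with its standard metric $\omega_M$ scaled so that
$c_1(\omega_M)=\lambda\omega_M$. A {\it linear chart} $w=(w_1,\dots,w_n)$ at
$p\in M$ is a standard affine chart centred at $p$, in which the stabiliser of
$p$ acts as $U(n)$. A metric of constant holomorphic sectional curvature on
$X^\circ$ has a multivalued developing map $\dev$ to $M$. We also write $w$ for
$w\circ\dev$.

\begin{theorem}\label{cone}
Let $\omega$ be a K\"ahler--Einstein metric on $(X,\Delta)$ of constant
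holomorphic sectional curvature.

1) The metric completion of $X^\circ$ is $X$, with its usual topology.

2) Near each $x\in X$ the holonomy of $\dev$ fixes a point $p\in M$, and
$d(x,y)={\rm dist}_M(p,\dev(y))$. In a linear chart at $p$ the Euler field
$e=\sum w_j\partial/\partial w_j$ extends holomorphically to a neighbourhood of
$x$, and its backward flow contracts this neighbourhood to $x$.

3) Near a point of $D_i\setminus\Sigma$ there are coordinates in which
$w=(z_1^{1-a_i},z_2,\dots,z_n)$.

4) If $\lambda=0$, then $\omega$ is a $PK$ metric.
\end{theorem}

The main result of the paper is the following.

\begin{theorem}\label{main}
Let $(X,\Delta)$ be a projective klt pair with a K\"ahler--Einstein metric
$\omega$ in the class $L$. Then
$$\MY(X,\Delta)\cdot L^{n-2}\ge0,$$
and the following conditions are equivalent:

a) $\MY(X,\Delta)\cdot L^{n-2}=0$;

b) $\MY(X,\Delta)=0$ in $H_{2n-4}(X,\mathbb R)$;

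c) $\omega$ has constant holomorphic sectional curvature.

\noindent In particular, if $K_X+\Delta\equiv0$ then
$c_2(X,\Delta)\cdot L^{n-2}\ge0$ for every K\"ahler class $L$. If equality holds
for one class, then every K\"ahler class contains a $PK$ metric.
\end{theorem}

\subsection{Hyperplane arrangements}

Let $\Delta=\sum a_HH$ be a weighted hyperplane arrangement in $\CP^n$, and put
$|a|=\sum a_H$. A subspace $Z$ of codimension $2$ is {\it multiple} if it lies
in at least three of the hyperplanes. In that case we put
$a_Z=\frac12\sum_{H\supset Z}a_H$. Let $B_H+1$ be the number of multiple
subspaces in $H$. The {\it Hirzebruch quadratic form} of [dBP2, dBP3] is
$$Q(a)=\sum_{Z\ {\rm multiple}}a_Z^2-\frac12\sum_HB_Ha_H^2-\frac{|a|^2}{2(n+1)}.$$

\begin{corollary}\label{arr}
Suppose that $a_H>0$, and that every non-empty intersection $V\ne\CP^n$ of
hyperplanes of the arrangement satisfies
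\begin{equation}\label{stable}
\sum_{H\supset V}a_H<\min\Big(1,\frac{|a|}{n+1}\Big)\,{\rm codim}\,V .
\end{equation}
Then $Q(a)\le0$. Equality holds if and only if $(\CP^n,\Delta)$ carries a
K\"ahler--Einstein metric of constant holomorphic sectional curvature. This
curvature has the sign of $n+1-|a|$.
\end{corollary}

The inequality is due to [dBP2]. The case $|a|=n+1$ is the theorem of [dBP3],
and of [Pa] when $n=2$. For $|a|<n+1$, condition (\ref{stable}) is exactly the
stability hypothesis in the conjecture of [dBP2]. For $|a|>n+1$ it is the klt
condition, without which a metric as in Definition \ref{KE} would have infinite
volume.

Theorems \ref{energy}, \ref{cone} and \ref{main} are proved in Sections 4, 5
and 7.

\section{Examples}

{\bf Nodes.} Suppose that along $Z$ the variety is smooth and $\Delta$ has two
transversal branches, with coefficients $a$ and $a'$. The blow-up with weights
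$(v,v')$ has $A=(1-a)v+(1-a')v'$ and $\vol=1/vv'$. Optimising the weights gives
$$\nu(Z)\le\nu^\circ(Z):=(1-a)(1-a').$$

{\bf Ordinary multiple points.} If there are at least three pairwise
transversal branches, with sum of coefficients $2a_Z$, then the ordinary
blow-up gives
$$\nu(Z)\le\nu^\circ(Z):=(1-a_Z)^2.$$

{\bf Cusps.} At an ordinary cusp with coefficient $a<\frac56$, the blow-up with
weights $(2,3)$ gives $\nu\le(5-6a)^2/24$. Take the sextic with nine cusps in
$\CP^2$ and $a=\frac12$. Then $K_X+\Delta\equiv0$ and
$c_2\le3-\frac92+\frac96=0$. So Theorem \ref{main} recovers the $PK$ metric of
[Pa, Example 2] from the numerical data alone.

\begin{lemma}\label{Q}
For a hyperplane arrangement, replace every $\nu(Z)$ by $\nu^\circ(Z)$ in
$\MY(\CP^n,\Delta)$. The resulting class has degree $-2(n+1)Q(a)$.
\end{lemma}

{\bf Proof.} Outside codimension $3$ the constructible function equals
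$$1-\sum_Ha_H{\bf1}_H+\sum_Z\Big(\nu^\circ(Z)-1+\sum_{H\supset Z}a_H\Big){\bf1}_Z .$$
The bracket is $a_Ha_{H'}$ at a node and $a_Z^2$ at a multiple subspace. The
sum of $a_Ha_{H'}$ over the nodes is
$\frac12|a|^2-2\sum a_Z^2+\frac12\sum B_Ha_H^2$. Hence
$$\deg c_2=\frac{n(n+1)}2-n|a|+\frac{|a|^2}2-\sum a_Z^2+\frac12\sum B_Ha_H^2 .$$
Together with $\deg c_1=n+1-|a|$ this gives the formula. \qed

\section{Vector bundles on ramified covers}

Fix a Koll\'ar component $\Gamma_Z$ over each $Z$, and a log resolution $W$
that dominates $X_{\Gamma_Z}$ over the generic point of $Z$. In this section we
construct vector bundles whose Chern classes approximate those of the pair.
The use of covers goes back to Miyaoka and is central in [La, GT].

\subsection{Forms with fractional poles}

Choose a finite set of rational functions on $W$ that contains a local equation
of every component of $D$ near every point. Let $U\subset X^\circ$ be an affine
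open set on which they are all invertible. Adjoin their $m$-th roots, normalise
$W$ in this extension, and resolve equivariantly. We get a smooth projective
$Y\to W$, which over $U$ is an \'etale Galois cover with a group $\mathcal G$.
Every component of $D$ becomes divisible by $m$ on $Y$. The set $U$ does not
depend on $m$, and we take $m$ as divisible as needed.

We omit pull-backs to $Y$ from the notation. Integrals over $Y$ and
push-forwards $\pi_*$ from $Y$ to $X$ are always divided by $|\mathcal G|$.

Let $\Delta'=\sum a_i'D_i$, with $a_i'$ rational and $0<a_i'\le a_i$. Let
$\widehat\Omega\subset\Omega_W(\log D)$ be the kernel, on $Y$, of the residue
maps to $\cO/\cO(-(1-a_i')\widetilde D_i)$. This is a vector bundle. It is
generated by $z^{-a_i'}dz$ for a local equation $z$ of $\widetilde D_i$, by
$dx/x$ for local equations $x$ of the $J_k$, and by the holomorphic forms on
$W$.

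\begin{lemma}\label{csm}
Let $\nu_0$ be the function equal to $1$ on $X^\circ$, to $1-a_i'$ on
$D_i\setminus\Sigma$, and to $0$ on $\Sigma$. Then $\pi_*c_2(\widehat\Omega)$
is the component of dimension $n-2$ of $c_{SM}(\nu_0)$.
\end{lemma}

{\bf Proof.} By the definition of $\widehat\Omega$,
$$c(\widehat\Omega^\vee)=c(T_W(-\log J))\prod_i
\Big((1-a_i')+\frac{a_i'}{1+\widetilde D_i}\Big).$$
For a normal crossing divisor $N$ one has
$c(T_W(-\log N))=c_{SM}({\bf1}_{W\setminus N})$ [Al]. Expanding the product
gives $c(\widehat\Omega^\vee)=c_{SM}(\nu_0\circ\pi)$. It remains to use that
$c_{SM}$ commutes with push-forward [Ma]. \qed

\subsection{Modification along the exceptional divisor}

Classes of dimension $n-2$ do not change when a subset of codimension $3$ is
removed from $X$. We remove such subsets of $\Sigma$ freely, and call what
remains $X_1$. Since klt singularities are $\mathbb Q$-factorial in codimension
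$2$, the class $(K_X+\Delta')^2$ is defined.

\begin{proposition}\label{bundle}
After blowing up $Y$ outside the preimage of $U$, there is a
$\mathcal G$-equivariant locally free subsheaf $E\subset\widehat\Omega$, equal
to $\Omega_X$ over $U$, such that
$$\pi_*c_1(E)=K_X+\Delta',\qquad \pi_*c_1(E)^2=(K_X+\Delta')^2,$$
$$\pi_*c_2(E)=\pi_*c_2(\widehat\Omega)
+\tfrac14\sum_ZA'(\Gamma_Z)^2\,\vol(\Gamma_Z)[Z].$$
Here $A'$ is the log discrepancy with respect to $(X,\Delta')$.
\end{proposition}

{\bf Proof.} We may assume that the $Z$ are smooth and disjoint in $X_1$, and
we work near one of them. Let $q:W\to X_\Gamma$ be the natural map. Put
$F=q^*\Gamma$ and $A=A'(\Gamma)$. Then
$$c_1(\widehat\Omega)=\pi^*(K_X+\Delta')+AF+G .$$
The divisor $G$ is $q$-exceptional, and it is effective because
$(X_\Gamma,\Gamma+\Delta')$ is plt. In particular $\pi_*(F\cdot G)=0$.

Choose functions $t_1,\dots,t_{n-2}$ that restrict to local coordinates on $Z$.
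By generic smoothness we may assume that $t\circ\pi$ is a submersion on every
stratum of $D$ near $\pi^{-1}(Z)$. Then the $dt_j$ span a trivial subbundle of
$\widehat\Omega$. Let $R$ be the quotient, which has rank $2$.

Over the generic point of $Z$ the set $q({\rm supp}\,G)$ is finite. So there is
a rational function $z$ whose divisor near this set is a positive multiple of
$\Gamma$. The form $dz/z$ has non-zero residue along each component of $G$,
while the $dt_j$ have zero residue. Hence $dz/z$ spans a subbundle of $R$ near
$G$, with quotient $\det\widehat\Omega$. Define
\begin{equation}\label{R1}
R_1=\cO\,\frac{dz}z+R(-G),\qquad R_2=R_1\big(-\tfrac12AF\big),
\end{equation}
where $R_1=R$ away from $G$. Let $E$ be the preimage of $R_2$ in
$\widehat\Omega$. It is locally free over $X_1$, and
$c_1(E)=\pi^*(K_X+\Delta')$ there.

The sheaf $R/R_1$ is the restriction of $\det\widehat\Omega$ to $G$. The sheaf
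$R_1/R_2$ is the restriction of $R_1$ to $\frac12AF$. Therefore
$$\pi_*\big(\ch_2(\widehat\Omega)-\ch_2(E)\big)
=\pi_*\big(G^2-\tfrac12G^2\big)+\pi_*\big(\tfrac12A^2F^2-\tfrac14A^2F^2\big).$$
Also $\pi_*(c_1(\widehat\Omega)^2-c_1(E)^2)=\pi_*(A^2F^2+G^2)$. Since
$c_2=\frac12c_1^2-\ch_2$, we get
$$\pi_*\big(c_2(E)-c_2(\widehat\Omega)\big)=-\tfrac14A^2\pi_*F^2
=\tfrac14A^2\,\vol(\Gamma)[Z].$$

Finally, extend $E$ to an invariant coherent subsheaf of $\widehat\Omega$ on
all of $Y$. Blow up equivariantly over $X\setminus X_1$ until its pull-back
modulo torsion is locally free. This does not affect the three formulas. \qed

\section{The curvature integral}

In this section we prove Theorem \ref{energy}.

\subsection{A description of the proof}

The metric $\omega$ induces a Hermitian--Einstein metric $g$ on $E$ over $U$.
We cannot apply the Chern--Weil formula to $g$, because little is known about
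$g$ near $\Sigma$. Instead we add a small smooth metric to a truncation of $g$.
The mean curvature of the sum has a good upper bound, and its integral is
topological, so it is close to a constant in $L^1$. The heat flow makes it
uniformly close to a constant, and we show that the flow hardly moves the
metric over $U$. The theorem then follows by semicontinuity. Passing to the
limit in the heat flow on a resolution is an idea of Bando and Siu [BS].

We write $\Theta_h$ for $\frac i{2\pi}$ times the curvature of a Hermitian
metric $h$, and define $\Lambda$ by
$n\,\alpha\wedge\omega^{n-1}=(\Lambda\alpha)\,\omega^n$. For any K\"ahler form
$\omega$ one has, pointwise,
\begin{equation}\label{CW}
\big(|\Theta_h|^2-|\Lambda\Theta_h|^2\big)\,\omega^n
=-2n(n-1)\,\ch_2(h)\wedge\omega^{n-2}.
\end{equation}
With $\mu=-\lambda$, the metric $g$ on $\Omega_X$ satisfies
$\Lambda\Theta_g=\mu\,\Id$.

\subsection{A lower bound for the metric}

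Fix a K\"ahler form $\omega_W$ on $W$. Put $\varphi_c=\varepsilon\sum
|s_i|^{2(1-a_i)}$ with $\varepsilon$ small, and let
$\omega_c=\omega_W+dd^c\varphi_c$ be the model cone metric. The next lemma is a
global form of an estimate of Guenancia and P\u aun [GP].

\begin{lemma}\label{lower}
There are $C$ and $N$ such that $\omega\ge C^{-1}|s_J|^{2N}\omega_c$. In
particular $\omega$ is quasi-isometric to $\omega_c$ near every point of
$X\setminus\Sigma$.
\end{lemma}

{\bf Proof.} Put $\theta=\pi^*\omega_X$. By Definition \ref{KE},
$$(\theta+dd^c\varphi)^n=e^{\psi^+-\psi^-}\prod|s_i|^{-2a_i}dV,$$
where each of $\psi^\pm$ is quasi-plurisubharmonic, and is the sum of a bounded
function and non-negative multiples of the $\log|s_k|^2$. Choose smooth
$\psi_j^\pm$ decreasing to $\psi^\pm$ with $dd^c\psi_j^\pm\ge-C\omega_W$. Let
$\omega_j=\theta+\frac1j\omega_W+dd^c\varphi_j$ solve the same equation with
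$\psi^\pm_j$ in place of $\psi^\pm$, up to a normalising constant. The
densities are bounded in some $L^p$, $p>1$. So the suitably normalised
$\varphi_j$ are uniformly bounded and converge to $\varphi$ in $L^1$ ([EGZ,
DP]; see [BBEGZ, Appendix B]).

By [GP, Theorem A], each $\omega_j$ is quasi-isometric to $\omega_c$. By [JMR,
Proposition A.1], the bisectional curvature of $\omega_c$ is bounded above,
because the $\widetilde D_i$ are smooth and disjoint. Off the $\widetilde D_i$
we have $c_1(\omega_j)\ge-(C\omega_W+dd^c\psi_j^+)$, and we may take the form in
brackets to be non-negative. With $T_j=\tr_{\omega_j}\omega_c$, the Chern--Lu
inequality gives
$$\Lambda_{\omega_j}dd^c(\log T_j+\psi_j^+)\ge-CT_j .$$
Since $\pi$ is a composition of blow-ups, there is a function $\chi$ with
logarithmic poles exactly along $J$ such that $\theta+dd^c\chi\ge\delta\omega_W$
for some $\delta>0$. For a large constant $C_1$ and $0<\eta\le1$, put
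$$u=\log T_j+\psi_j^+-C_1(\varphi_j-\chi-\delta\varphi_c)+\eta\sum\log|s_i|^2 .$$
Then $\Lambda_{\omega_j}dd^cu\ge T_j-C$, and $u\to-\infty$ along $D$. At a
maximum of $u$ we have $T_j\le C$, so $u\le C$ everywhere. Letting $\eta\to0$
gives $T_j\le Ce^{-\psi^+-C_1\chi}$. The first claim follows as $j\to\infty$.
The second follows from the first and the bound on the volume form. \qed

\subsection{Almost Einstein metrics}

Decompose $\Omega_U=\bigoplus\Omega_\alpha$ into parallel orthogonal subbundles
with irreducible holonomy. Take $Y$ and $E$ from Proposition \ref{bundle}. Since
$E\subset\widehat\Omega$ and $a_i'\le a_i$, Lemma \ref{lower} gives, with a
larger $N$,
\begin{equation}\label{dom}
g\le C|s_J|^{-2N}h
\end{equation}
for any smooth metric $h$ on $E$.

The ratio $\det g/\det h$ is bounded below by a power of the distance to the
complement of $U$ in $Y$. So the parallel projections onto the $\Omega_\alpha$
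have polynomial growth, and they are meromorphic on $Y$. After further
equivariant blow-ups outside the preimage of $U$, the partial sums of the
$\Omega_\alpha$ extend to a filtration of $E$ by subbundles. Let $E_\alpha$ be
the graded pieces. Then $\ch(E)=\sum\ch(E_\alpha)$, and (\ref{dom}) holds on
each $E_\alpha$.

Now choose a sequence $\Delta_j'\to\Delta$, with corresponding $Y_j$, $E_j$ and
$E_{j,\alpha}$. All auxiliary data below are chosen invariant under the Galois
group, so that they descend to $U$.

\begin{lemma}\label{almost}
There are K\"ahler forms $\omega_j$ on $Y_j$ and smooth metrics $k_{j,\alpha}$
on $E_{j,\alpha}$ such that $\omega_j\to\omega$ and $k_{j,\alpha}\to g$ in
$C^\infty_{\rm loc}(U)$, and
$$\int_{Y_j}|\Lambda_{\omega_j}\Theta_{k_{j,\alpha}}-\mu\,\Id|\,\omega_j^n\to0,
\qquad[\omega_j]^n\to L^n,$$
$$\ch_2(E_j)\cdot\big([\omega_j]^{n-2}-L^{n-2}\big)\to0 .$$
\end{lemma}

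{\bf Proof.} We fix $j$ and drop it from the notation. Let $D_Y$ be the divisor
complementary to the preimage of $U$, with canonical section $s_Y$,
$|s_Y|\le1$. Choose a K\"ahler form $\omega_Y$ with
$dd^c\log|s_Y|^2\ge-\frac12\omega_Y$. Using a regularised maximum, put
$$\omega_\tau=\pi^*\omega_X+\tau\omega_Y+
dd^c\,\widetilde\max\big(\varphi+\tau\log|s_Y|^2,\,-\sup|\varphi|-2\big).$$
These are smooth K\"ahler forms on $Y$ in the classes $L+\tau[\omega_Y]$. They
converge to $\omega$ in $C^\infty_{\rm loc}(U)$ as $\tau\to0$. From now on
$\Lambda$ refers to $\omega_\tau$.

Let $B=2NJ+\eta D_Y$ with $\eta>0$, and let $\rho=-\log|s_B|^2$. The function
$\rho$ is proper on $U$, and $dd^c\rho=\theta_B$ extends to a smooth form on
$Y$. By (\ref{dom}), $g\le Ce^{\rho/2}h$. Since $\pi(J)$ has codimension at
least $2$, we have $B\cdot L^{n-1}=O(\eta)$.

Put $m_\tau=\omega_Y\wedge\omega_\tau^{n-1}+\omega_\tau^n$. As $\varphi$ is
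bounded, the Bedford--Taylor products of $\omega$ put no mass on $D_Y$. Hence
\begin{equation}\label{tail}
\lim_{\ell\to\infty}\ \limsup_{\tau\to0}\ m_\tau(\{\rho>\ell\})=0 .
\end{equation}
If $\kappa$ is a smooth increasing function, equal to $0$ near $-\infty$ and to
$1$ near $+\infty$, then Stokes' formula gives
\begin{equation}\label{stokes}
\int\kappa'(\rho)\,d\rho\wedge d^c\rho\wedge\omega_\tau^{n-1}
=B\cdot[\omega_\tau]^{n-1}-\int\kappa(\rho)\,\theta_B\wedge\omega_\tau^{n-1}.
\end{equation}

Let $\Xi$ be a convex function with $\Xi=0$ on $(-\infty,\ell]$ and $\Xi'=1$ on
$[\ell+1,\infty)$. Let $\chi_0$ be a fixed cut-off function, equal to $1$ on
$(-\infty,0]$ and to $0$ on $[1,\infty)$. For $\ell'>\ell$ and $\delta>0$
define a smooth metric on $E_\alpha$ by
$$k=k'+\delta h,\qquad k'=\chi_0(\rho-\ell')^2e^{-\Xi(\rho)}g .$$
Where $k'\ne0$, the metric $k$ is induced on the diagonal subbundle of
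$(E_\alpha,k')\oplus(E_\alpha,\delta h)$. Curvature decreases in subbundles, so
$$k(\Lambda\Theta_kv,v)\le k'(\Lambda\Theta_{k'}v,v)+\delta\,h(\Lambda\Theta_hv,v).$$
We have $\delta h\le k$ everywhere, and $\delta h\le C_\ell\,\delta k$ on
$\{\rho\le\ell\}$. We also have
$e^{-\Xi(\rho)}g\le C\delta^{-1}e^{\ell-\rho/2}k$. It follows that
$\Lambda\Theta_k-\mu\,\Id\le f\,\Id$, where
\begin{align*}
f={}&|\Lambda dd^c\Xi(\rho)|
+C(1+\Lambda\omega_Y)\big(C_\ell\,\delta+{\bf1}_{\rho>\ell}\big)\\
&+C\delta^{-1}e^{\ell-\ell'/2}\Lambda(d\rho\wedge d^c\rho+\omega_Y)\,
{\bf1}_{\ell'\le\rho\le\ell'+1}
+|\Lambda\Theta_g-\mu\,\Id|\,{\bf1}_{\rho\le\ell'+1}.
\end{align*}

We integrate against $\omega_\tau^n$. By (\ref{stokes}) with $\kappa=\Xi'$, the
first term contributes at most
$nB\cdot[\omega_\tau]^{n-1}+Cm_\tau(\{\rho>\ell\})$. By (\ref{stokes}) again,
the third contributes at most $C\delta^{-1}e^{\ell-\ell'/2}$. The fourth tends
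to $0$ with $\tau$. Choose in turn $\eta$ small, $\ell$ large, $\delta$ small,
$\ell'$ large and $\tau$ small. By (\ref{tail}) we can make $\int
f\omega_\tau^n$ as small as we wish, and at the same time make
$(k,\omega_\tau)$ as close as we wish to $(g,\omega)$ on a given compact subset
of $U$.

A Hermitian endomorphism $S\le f\,\Id$ of rank at most $n$, with $f\ge0$,
satisfies $|S|\le2nf-\tr S$. For $S_\alpha=\Lambda\Theta_k-\mu\,\Id$ on
$E_\alpha$ we have
$$\sum_\alpha\int\tr S_\alpha\,\omega_\tau^n
=n\big(c_1(E)\cdot[\omega_\tau]^{n-1}-\mu[\omega_\tau]^n\big)
\longrightarrow n(\Delta_j'-\Delta)\cdot L^{n-1}$$
as $\tau\to0$. The right side tends to $0$ as $j\to\infty$. So the lemma
follows on taking $\omega_j=\omega_\tau$ with $\tau=\tau_j$ small enough. \qed

\subsection{The heat flow}

Fix $\alpha$ and write $k_j=k_{j,\alpha}$. Donaldson's flow
$h^{-1}\dot h=-(\Lambda\Theta_h-\mu\,\Id)$ on $(Y_j,\omega_j)$, starting from
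$k_j$, exists for all time. Along it $|\Lambda\Theta_h-\mu\,\Id|$ is a
subsolution of the heat equation [Do, Si]. A solution of the heat equation on a
compact manifold converges uniformly to its mean value. So by Lemma
\ref{almost}, running the flow long enough gives invariant metrics $h_j$ with
\begin{equation}\label{sup}
\sup_{Y_j}|\Lambda_{\omega_j}\Theta_{h_j}-\mu\,\Id|\to0 .
\end{equation}

\begin{lemma}\label{close}
After multiplying the $h_j$ by constants, the endomorphisms
$\sigma_j=k_j^{-1}h_j$ and their inverses are locally uniformly bounded on $U$,
and $\sigma_j\to\Id$ in $W^{1,2}_{\rm loc}(U)$.
\end{lemma}

{\bf Proof.} Write $\Box=\Lambda_{\omega_j}dd^c$ and $u=\tr\sigma_j$. Let $f_j$
be the sum of the norms of $\Lambda\Theta-\mu\,\Id$ for $k_j$ and for $h_j$.
Then $f_j\to0$ both in $L^1(Y_j)$ and locally uniformly on $U$. The standard
formula [Si, Lemma 3.1] and the Cauchy--Schwarz inequality give
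$$\Box u\ge P-f_ju,\qquad\Lambda(du\wedge d^cu)\le uP,$$
where $P$ is a fixed positive multiple of
$|(\bar\partial\sigma_j)\sigma_j^{-1/2}|^2$. Hence
\begin{equation}\label{logs}
\Box\log u\ge-f_j,\qquad\Box\log(1+u)\ge\frac P{(1+u)^2}-f_j .
\end{equation}

Scale $h_j$ so that $\log u$ has median $0$ on a fixed ball in $U$. Let $\phi$
be a bounded positive function with $\phi'(t)=(1+|t|)^{-3/2}$. Multiply the
first inequality in (\ref{logs}) by $\phi(\log u)$ and integrate over $Y_j$.
This shows that the function
$$v={\rm sign}(\log u)\big((1+|\log u|)^{1/4}-1\big)$$
satisfies $\int|dv|^2\omega_j^n\to0$. Since $U$ is connected, the Poincar\'e
inequality gives $v\to0$ in $L^2_{\rm loc}(U)$. So $u\to1$ locally in measure,
and $\log u$ is bounded in $L^{1/2}_{\rm loc}(U)$. By the local maximum
principle for subsolutions, $u$ is locally uniformly bounded.

Integrating the second inequality in (\ref{logs}) now gives
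$\bar\partial\sigma_j\to0$ in $L^2_{\rm loc}(U)$. As $\sigma_j$ is
self-adjoint, its full covariant derivative tends to $0$. So every subsequence
has a further subsequence converging in $W^{1,2}_{\rm loc}$ to a parallel
self-adjoint endomorphism of $\Omega_\alpha$ of trace $1$. By irreducibility
this limit is scalar, and we rescale once more to make it $\Id$.

Finally, $\log\tr\sigma_j^{-1}$ also satisfies the first inequality in
(\ref{logs}), and it converges locally in measure to a constant. The same
argument bounds it from above. \qed

{\bf Proof of Theorem \ref{energy}.} By (\ref{CW}), (\ref{sup}) and Lemma
\ref{almost},
$$\sum_\alpha\int_{Y_j}|\Theta_{h_j}|^2\omega_j^n
=n\mu^2L^n-2n(n-1)\,\ch_2(E_j)\cdot L^{n-2}+o(1).$$
The right side converges, by Lemma \ref{csm} and Proposition \ref{bundle}. By
Lemma \ref{close},
$$\Theta_{h_j}=\Theta_{k_j}+\tfrac i{2\pi}\bar\partial
(\sigma_j^{-1}\partial_{k_j}\sigma_j)\longrightarrow\Theta_g$$
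in the sense of distributions on $U$. The sequence is bounded in $L^2_{\rm
loc}$, so it converges weakly there. The same holds for
$\sigma_j^{1/2}\Theta_{h_j}\sigma_j^{-1/2}$, whose $k_j$-norm is the $h_j$-norm
of $\Theta_{h_j}$. Lower semicontinuity of the norm and (\ref{CW}) give
$$-\int_U\ch_2(g)\wedge\omega^{n-2}\le-\lim\ch_2(E_j)\cdot L^{n-2}.$$
Both $\int c_1(\omega)^2\wedge\omega^{n-2}$ and $\lim c_1(E_j)^2\cdot L^{n-2}$
equal $\lambda^2L^n$. So the theorem holds with each $\nu(Z)$ replaced by
$\frac14A(\Gamma_Z)^2\vol(\Gamma_Z)$. Since $Z\cdot L^{n-2}>0$, it remains to
take the infimum over the $\Gamma_Z$. \qed

\section{Singularities of metrics of constant holomorphic curvature}

In this section we prove Theorem \ref{cone}. As in [Pa, dBP1], the main tool is
the Euler field. For local normal forms of such metrics see also [dB2]. In a
linear chart we write $\omega_M=dd^cK(w)$, where $K$ is a positive multiple of
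$\log(1+|w|^2)$, $|w|^2$ or $-\log(1-|w|^2)$.

\subsection{The developing map on the resolution}

\begin{lemma}\label{monomial}
Let $P$ be a small polydisc centred at $o\in W$, with $D=\{z_1\cdots z_l=0\}$.
The developing map of $P\setminus D$ has a limit $p(o)\in M$ at $o$, and this
point is fixed by the holonomy. In a suitable linear chart at $p(o)$,
$$w_j=z^{\alpha_j}f_j,\qquad\alpha_j\in[0,1)^l,\qquad f_j\in\cO(P).$$
\end{lemma}

{\bf Proof.} Let $\phi$ be a bounded plurisubharmonic potential of $\omega$ on
$P$. We use the following remark repeatedly. A bounded holomorphic function on
the universal cover of $P\setminus D$, whose monodromy is a unitary character,
has the form $z^\alpha f$ with $\alpha\in[0,1)^l$ and $f\in\cO(P)$. So it is
enough to prove that the limit exists.

{\it Case $\lambda>0$.} Lift $\dev$ to a multivalued map $\xi$ to $\C^{n+1}$
such that $\phi$ is the appropriate multiple of $\log|\xi|^2$. The monodromy of
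$\xi$ is unitary and abelian, and $|\xi|$ is bounded above and below.
Diagonalising the monodromy, we see that $\xi$ has a non-zero limit at $o$.

{\it Case $\lambda\le0$.} Let $T$ be the holonomy around a component of $D$,
and take a general transversal disc. Its area is finite, because $\phi$ is
bounded. So there are circles around the puncture whose lengths tend to zero.
Thus the displacement of $T$ has infimum zero. If $\lambda=0$, it follows that
$T$ has a fixed point. If $\lambda<0$, then $T$ is elliptic or parabolic.

Suppose that $T$ is parabolic. Let $b$ be the Busemann function of its fixed
point at infinity, scaled so that $dd^cb=\omega_M$. Then $b\circ\dev-\phi$ is a
single-valued harmonic function on the punctured disc. By the Schwarz lemma it
is $O(\log\log|z|^{-1})$, so it is bounded. Thus $\dev$ stays between two
horospheres.

But the displacement of $T$ is bounded below in such a region. Indeed, identify
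a horosphere with the Heisenberg group $\{(\zeta,v)\}$. If the affine unitary
action of $T$ on $\zeta$ has no fixed point, the claim is clear. Otherwise we
may assume that $T(\zeta,v)=(T_0\zeta,v+v_0)$, with $T_0$ unitary and
$v_0\ne0$. The displacement is then measured by the group element
$(T_0\zeta-\zeta,\ v_0\pm2\,{\rm Im}\langle T_0\zeta,\zeta\rangle)$. This
element stays away from the identity, since
$|{\rm Im}\langle T_0\zeta,\zeta\rangle|\le C|T_0\zeta-\zeta|^2$. We have a
contradiction, so $T$ is elliptic.

Commuting elliptic isometries have a common fixed point. Diagonalise the
holonomy in a linear chart at that point. Then $w_j=z^{\alpha_j}f_j$ with $f_j$
holomorphic on $P\setminus D$. Transversal discs have finite area, so the
Laurent series of $f_j$ along them have no negative terms. Hence $f_j\in\cO(P)$,
and $w$ has a limit at $o$. For $\lambda<0$ this limit lies inside the ball, by
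the maximum principle applied to $|w|^2$. \qed

\begin{lemma}\label{fix}
Every $x\in X$ has a neighbourhood $\mathcal U$ such that the holonomy of
$\mathcal U^\circ=\mathcal U\cap X^\circ$ fixes a point $p\in M$, and
$r={\rm dist}_M(p,\dev)$ tends to $0$ at $x$.
\end{lemma}

{\bf Proof.} Let $o\in\pi^{-1}(x)$, and let $\phi$ be the pull-back of a local
potential of $\omega$ at $x$. The function $\phi-K(w)$ is bounded and
pluriharmonic on $P\setminus D$, so it is pluriharmonic on $P$. Since $\phi$ is
constant on the fibre $\pi^{-1}(x)$, the function $K(w)$ is pluriharmonic along
the fibre.

On a dense open subset of each local component of the fibre, $w$ is a
multivalued holomorphic map. As $K$ is strictly plurisubharmonic, $w$ is locally
constant there. By continuity of $|w|$ we get $w=0$ on the fibre near $o$.

Regard $p(o)$ as a flat section, over $P\setminus D$, of the flat bundle with
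fibre $M$. We have shown that $p(o')=p(o)$ for all nearby points $o'$ of the
fibre. The fibre is compact, so these germs glue over a neighbourhood of it.
\qed

\subsection{The Euler field}

We shrink $\mathcal U$ so that $w$, taken in a linear chart at $p$, is small.
Then $\omega$ is uniformly equivalent to the flat metric $\sum|dw_j|^2$.

\begin{lemma}\label{field}
Near $x$ we have $\omega\ge c\,\omega_X$ for some $c>0$. Every holomorphic
vector field on $\mathcal U^\circ$ that is bounded with respect to $\omega$
extends to $\mathcal U$, and its flow preserves $X^\circ$.
\end{lemma}

{\bf Proof.} For $f\in\cO(\mathcal U)$ the function
$\sum|\partial f/\partial w_j|^2$ is single-valued and plurisubharmonic on
$\mathcal U^\circ$. By Lemma \ref{lower} it is locally bounded near the points
of $D_i\setminus\Sigma$, so it extends across them. Since $X$ is normal and
$\Sigma$ has codimension at least $2$, it also extends across $\Sigma$
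(Grauert--Remmert). Hence it is locally bounded. Applying this to the
coordinates of a local embedding of $X$ gives the first claim.

A bounded field therefore takes holomorphic functions to locally bounded ones,
so it extends by normality. If $z$ is a local equation of $D_i$, then
$|dz|_\omega=O(|z|^{a_i})$ by Lemma \ref{lower}. So the field is tangent to
$D_i$. Its flow preserves ${\rm Sing}\,X$ automatically. \qed

{\bf Proof of Theorem \ref{cone}.} {\it Parts 1) and 2).} The field $e$ is
invariant under $U(n)$, so it is single-valued, and Lemma \ref{field} applies
to it. Let $\Phi_t$ be its real flow, which multiplies $w$ by $\exp(t)$.

The trajectory $\{\Phi_t(y):t\le0\}$ of a point $y\in\mathcal U^\circ$ has
$\omega$-length $r(y)$. So its $\omega_X$-length is at most $Cr(y)$. For $y$
close to $x$ it therefore stays in $\mathcal U$ and converges in $X$. Since $X$
is normal, any two such points are joined by a path in $X^\circ$ close to $x$.
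The length of the image of this path under $\Phi_t$ tends to $0$ as
$t\to-\infty$. So all these trajectories have the same limit. Letting $y\to x$
shows that the limit is $x$. It follows that
$$d_{\omega_X}(x,y)\le Cr(y),\qquad d(y,y')\le r(y)+r(y').$$
Thus all sequences in $X^\circ$ that converge to $x$ are equivalent Cauchy
sequences. Conversely, Cauchy sequences converge in $X$, because
$\omega\ge c\,\omega_X$. This proves 1). As $r$ is $1$-Lipschitz, we also get
$d(x,y)=r(y)$ near $x$, which proves 2).

{\it Part 3).} Put $\beta=1-a_i$, and write $w_j=z_1^{\alpha_j}f_j$ as in Lemma
\ref{monomial}. The norm of $dw_j$ is bounded above and below. If $\alpha_j>0$,
then by Lemma \ref{lower} this norm is comparable to
$$|z_1|^{\alpha_j-\beta}\,|\alpha_jf_j+z_1\partial_1f_j|+O(|z_1|^{\alpha_j}).$$
This forces $\alpha_j=\beta$ and $f_j(x)\ne0$. The Jacobian of $w$ is comparable
to $|z_1|^{\beta-1}$. So exactly one index, say $j=1$, has $\alpha_j>0$, and
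$(z_1f_1^{1/\beta},w_2,\dots,w_n)$ are coordinates.

{\it Part 4).} For $\lambda=0$ the flow $\Phi_t$ acts by homotheties, and the
metric on $\{r<\varepsilon\}\cap X^\circ$ has the form $dr^2+r^2g_0$. So a
neighbourhood of $x$ is isometric to a neighbourhood of the tip of a Euclidean
cone. A compact length space with this property at every point is polyhedral,
by the theorem of Lebedeva and Petrunin [LP]. \qed

\section{Topological relations}

In this section $\omega$ has constant holomorphic sectional curvature. We prove
the following statement.

\begin{proposition}\label{relation}
There are numbers $\theta_Z\ge\nu(Z)$ such that $\MY(X,\Delta)$ becomes zero
when each $\nu(Z)$ is replaced by $\theta_Z$. Along nodes and ordinary multiple
points, $\theta_Z=\nu^\circ(Z)$.
\end{proposition}

We use locally abelian parabolic bundles on $(W,D)$ with real weights [IS, Mo].
Locally these are direct sums of line bundles $\cO(B)$, where $B$ is a real
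divisor supported on $D$. Their Chern classes are polynomials in the weights,
and for rational weights they are computed on covers. So the formulas of
Section 3 remain valid for $\Delta'=\Delta$. We choose $W$ so that, over the
general point of each $Z$, it is obtained from the minimal normal crossing
resolution of a transversal surface by blowing up nodes of $D$.

\subsection{The parabolic bundle of the metric}

By Lemma \ref{monomial}, the growth of $g$ defines a parabolic extension
$E^\flat$ of $\Omega_{X^\circ}$. It is generated locally by the multivalued
forms $dw_j$. In other words, the single-valued forms $z^{-\alpha_j}dw_j$ give a
frame with weights $\alpha_j$. By Lemma \ref{lower}, $E^\flat=\widehat\Omega$
outside $J$. By the condition on the volume form,
$c_1(E^\flat)=\pi^*(K_X+\Delta)$. Hence
$$\pi_*c_2(E^\flat)=\pi_*c_2(\widehat\Omega)+\sum_Z\theta_Z[Z],$$
where the localised Chern number $\theta_Z$ can be computed near a general
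point of $Z$.

\begin{lemma}\label{flat}
$2(n+1)c_2(E^\flat)-nc_1(E^\flat)^2=0$.
\end{lemma}

{\bf Proof.} In all three cases $M$ is an open subset of $\CP^n$, and its
holomorphic isometries are projective. So the Euler sequence of $\CP^n$ induces
an exact sequence on $X^\circ$,
$$0\to\cO\to\mathcal V\to T_X\to0,$$
in which the bundle ${\rm End}\,\mathcal V$ is flat.

In a chart of Lemma \ref{monomial}, trivialise the tautological line bundle by
the vector $(1,w)$. The constant vectors $e_0,\dots,e_n$ then form a multivalued
frame of $\mathcal V$ with diagonal unitary monodromy. These frames define a
parabolic extension of $\mathcal V$. The subbundle $\cO$ is spanned by
$e_0+\sum w_je_j$, and the quotient is generated by the $\partial/\partial w_j$.
So the sequence is an exact sequence of parabolic bundles, with quotient dual
to $E^\flat$.

In the induced single-valued frames, the flat connection of
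${\rm End}\,\mathcal V$ is diagonal and logarithmic, and its residues are the
parabolic weights. By Ohtsuki's residue formula [Oh], the parabolic class
$c_2({\rm End}\,\mathcal V)$ vanishes. This is the class in the statement. \qed

\subsection{Transversal cones}

\begin{lemma}\label{split}
Near a general point $x\in Z$, the pair $(X,\Delta)$ with the flat metric
$\sum|dw_j|^2$ is the product of a polydisc and a germ of a surface pair
$(S,\Delta_S)$. The Euler field is tangent to $S$.
\end{lemma}

{\bf Proof.} Let $t=(t_1,\dots,t_k)$ be orthonormal coordinates on the subspace
fixed by the local holonomy at $x$. The $t_j$ are bounded and single-valued, so
they are holomorphic near $x$.

The pair is topologically trivial along $Z$ near a general point. So for nearby
$x'\in Z$ the local fundamental group at $x'$ maps onto the one at $x$.
Therefore the limit of $w$ at $x'$ lies in the fixed subspace, and $|t|=|w|$ on
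$Z$. By Theorem \ref{cone}, $t|_Z$ vanishes only at $x$. Hence $k\ge n-2$.

The commuting fields $\partial/\partial t_j$ extend by Lemma \ref{field}, and
their flows split off a polydisc. They preserve $Z$, so $k=n-2$. We take
$S=\{t=0\}$. \qed

{\bf Proof of Proposition \ref{relation}.} By Lemmas \ref{csm} and \ref{flat},
it remains to compute $\theta_Z$. By Lemma \ref{split} this is a computation on
$S$. Let $R^\flat$ and $R$ be the rank $2$ bundles that correspond to $E^\flat$
and $\widehat\Omega$ on the resolution of $S$.

The imaginary part of $e$ acts on $S$ by holomorphic isometries fixing $x$. The
closure of this flow is a torus, and we linearise its action. If the torus has
rank $2$, the pair $(S,\Delta_S)$ is toric. If it has rank $1$, then $S$ is a
quasi-homogeneous singularity [Pi]. Its weighted blow-up $S_\Gamma$ then has a
single exceptional curve $\Gamma\cong\CP^1$, the space of orbits. Call a point
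of $\Gamma$ special if it is singular on $S_\Gamma$ or lies on the proper
transform of $\Delta_S$. If there are at most two special points, the pair is
again toric. So there are two cases.

{\it Case 1: at least three special points.} Near any point of $\Gamma$ there
are orbifold coordinates $(\xi,y)$ with $\Gamma=\{\xi=0\}$,
$e=\gamma\,\xi\partial_\xi$ and $\Delta_S=a\{y=0\}$, where $a\in[0,1)$ and
$\gamma>0$. In particular $(S_\Gamma,\Gamma+\Delta_S)$ is plt.

The forms $d\xi/\xi$ and $y^{-a}dy$ are invariant under $e$, while the flat
metric is homogeneous. Using Lemma \ref{lower} on a level set of $|\xi|$, we see
that $R^\flat$ is generated by
$$\xi^{1/\gamma}\,\frac{d\xi}\xi,\qquad\xi^{1/\gamma}\,y^{-a}dy .$$
Since $\det R^\flat$ is the pull-back of $K_S+\Delta_S$, the function
$\xi^{1/\gamma}$ is a local equation of $\frac12A(\Gamma)\Gamma$.

On the resolution, the forms $d\xi/\xi$ and $y^{-a}dy$ generate a subsheaf of
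$R$ that contains $d\xi/\xi$ and has determinant $(\det R)(-G)$. It is
therefore the bundle $R_1$ of (\ref{R1}), with $z$ a power of $\xi$. Thus
$R^\flat=R_2$, and the computation in Proposition \ref{bundle} gives
$$\theta_Z=\tfrac14A(\Gamma)^2\vol(\Gamma).$$

The curve $\Gamma$ is the only vertex of valency at least $3$ in the dual graph
of $D$ over $S$. So it is invariant under the monodromy along $Z$, and it is
the fibre of a component of $J$. Contracting the other exceptional curves over
the generic point of $Z$ gives a Koll\'ar component. Hence $\nu(Z)\le\theta_Z$.
At an ordinary multiple point $\Gamma$ is the ordinary blow-up, so
$\theta_Z=\nu^\circ(Z)$.

{\it Case 2: the pair is toric.} Now $S=\C^2/\mathbb Z_m$, for a diagonal
action that is free outside the origin. We have
$\Delta_S=(1-\beta_1)S_1+(1-\beta_2)S_2$, where $S_i=\{z_i=0\}$ and
$0<\beta_i\le1$.

The squared norms of the forms $z_i^{\beta_i-1}dz_i$ in the flat metric are
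plurisubharmonic. They are locally bounded on $\C^2\setminus0$ by Lemma
\ref{lower}, so they are bounded near $0$. The norm of the wedge product of the
two forms is bounded below, by the condition on the volume form. So these forms
generate $R^\flat$. In the basis $dz_1/z_1$, $dz_2/z_2$ we therefore have
$$R^\flat=\bigoplus_i\cO(-\beta_i\pi^*S_i),\qquad
R=\bigoplus_i\cO(-\beta_i\widetilde S_i).$$
The proper transforms $\widetilde S_i$ are disjoint and $S_1\cdot S_2=1/m$. So
$\theta_Z=\beta_1\beta_2/m$. At a node this is $\nu^\circ(Z)$.

The toric divisor with orders $(v_1,v_2)$ on $(z_1,z_2)$ is a Koll\'ar
component of the surface pair, and it has
$$\tfrac14A^2\vol=\frac{(\beta_1v_1+\beta_2v_2)^2}{4m\,v_1v_2}.$$
This tends to $\theta_Z$ as the direction of $v$ tends to that of
$v^0=(1/\beta_1,1/\beta_2)$.

It remains to check that such divisors can be defined over the generic point of
$Z$. The dual graph of $D$ over $S$ is a chain. If $\beta_2=1$, so that
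$\widetilde S_2$ is not in $D$, then $v^0_2\le v^0_1$, whereas the exceptional
curve meeting $\widetilde S_2$ has $v_2\ge v_1$. The same holds with the indices
exchanged. So $v^0$ lies between the rays of the two ends of the chain. It can
therefore be approximated by components of $D$ and by divisors obtained by
blowing up nodes. If the monodromy along $Z$ fixes the chain, all of these are
invariant. If it reverses the chain, then $\beta_1=\beta_2$, and we use the
invariant divisor with $v_1=v_2$. In both cases $\nu(Z)\le\theta_Z$. \qed

\section{Theorem of existence}

{\bf Proof of Theorem \ref{main}.} The integrand in Theorem \ref{energy} is a
positive multiple of $|R^0|^2\omega^n$. This gives the inequality, and shows
that a) implies c). Clearly b) implies a).

Assume c). By Proposition \ref{relation},
\begin{equation}\label{last}
\MY(X,\Delta)=-2(n+1)\sum_Z\big(\theta_Z-\nu(Z)\big)[Z],
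\qquad\theta_Z\ge\nu(Z).
\end{equation}
The left side has non-negative product with $L^{n-2}$, and $Z\cdot L^{n-2}>0$.
So $\theta_Z=\nu(Z)$ for every $Z$, and b) holds.

If $K_X+\Delta\equiv0$, every K\"ahler class contains a Ricci-flat metric.
Condition b) does not depend on the class. So the last assertion follows from
part 4) of Theorem \ref{cone}. \qed

{\bf Proof of Corollary \ref{arr}.} By (\ref{stable}) the pair is klt. So for
$|a|\ge n+1$ it has a K\"ahler--Einstein metric.

For $|a|<n+1$ we use an interpolation argument of Berman [Be]. Write
$\Delta=t_0\Delta_0$ with $t_0=|a|/(n+1)$. By (\ref{stable}), the pair
$(\CP^n,\Delta_0)$ is klt, and $K+\Delta_0\equiv0$. Consider the Mabuchi
functional of $(\CP^n,t\Delta_0)$ on the potentials of a fixed K\"ahler class.
Up to additive constants it is affine in $t$. For $t=0$ it is bounded below,
because of the Fubini--Study metric. For $t=1$ it is the entropy with respect to
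a measure with density in some $L^p$, $p>1$, so it is coercive. Hence it is
coercive for $t=t_0$, and it has a minimiser, which is a K\"ahler--Einstein
metric [Be, BBEGZ].

Since $\nu(Z)\le\nu^\circ(Z)$, Lemma \ref{Q} and Theorem \ref{main} give
$$-2(n+1)Q(a)\ge\deg\MY(\CP^n,\Delta)\ge0 .$$
If $Q(a)=0$, the metric has constant holomorphic sectional curvature by Theorem
\ref{main}. Conversely, if such a metric exists, then $Q(a)=0$ by Proposition
\ref{relation} and Lemma \ref{Q}. \qed

\section{Further questions}

Theorem \ref{energy} is an inequality, and we have shown it to be an equality
only when the holomorphic sectional curvature is constant. We expect equality
for all K\"ahler--Einstein metrics; for line arrangements compare [dBS]. In the
terms of Section 4, one has to show that no curvature is lost at $D$ when $h_j$
converges to $g$ and the Koll\'ar components approach the infimum.

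Corollary \ref{arr} does not cover the weights with $|a|>n+1$ that are not klt,
which the conjecture of [dBP2] also allows. The examples of [CHL] show that one
must then modify $\CP^n$ birationally, and that cusps can appear. Theorem
\ref{main} applies to the modified pair whenever it is klt with ample log
canonical class. Cusps would require a version of the theorem for log canonical
pairs.

We have used projectivity to construct the covers in Section 3. It is natural
to ask whether all the results hold for compact K\"ahler pairs.

\begin{thebibliography}{BBEGZ}

\bibitem[Al]{Al} P. Aluffi. Differential forms with logarithmic poles and
Chern--Schwartz--MacPherson classes of singular varieties. {\it C. R. Acad.
Sci. Paris} {\bf 329} (1999), 619--624.

\bibitem[BS]{BS} S. Bando, Y.-T. Siu. Stable sheaves and Einstein--Hermitian
metrics. {\it Geometry and analysis on complex manifolds}, World Scientific
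(1994), 39--50.

\bibitem[Be]{Be} R. Berman. A thermodynamical formalism for Monge--Amp\`ere
equations, Moser--Trudinger inequalities and K\"ahler--Einstein metrics.
{\it Adv. Math.} {\bf 248} (2013), 1254--1297.

\bibitem[BBEGZ]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj,
A. Zeriahi. K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano
varieties. {\it J. Reine Angew. Math.} {\bf 751} (2019), 27--89.

\bibitem[dB1]{dB1} M. de Borbon. K\"ahler--Einstein cone metrics and parabolic
bundles. arXiv:2609.24597.

\bibitem[dB2]{dB2} M. de Borbon. Local classification of chsc K\"ahler metrics
with cone singularities. arXiv:2609.11760.

\bibitem[dBP1]{dBP1} M. de Borbon, D. Panov. Polyhedral K\"ahler cone metrics on
$\C^n$ singular at hyperplane arrangements. arXiv:2106.13224.

\bibitem[dBP2]{dBP2} M. de Borbon, D. Panov. A Miyaoka--Yau inequality for
hyperplane arrangements in $\CP^n$. {\it J. London Math. Soc.} {\bf 113} (2026).
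arXiv:2411.09573.

\bibitem[dBP3]{dBP3} M. de Borbon, D. Panov. Polyhedral K\"ahler metrics on
$\CP^n$. arXiv:2510.17447.

\bibitem[dBP4]{dBP4} M. de Borbon, D. Panov. The Hirzebruch quadratic form of a
hyperplane arrangement and flat logarithmic connections. arXiv:2601.15430.

\bibitem[dBS]{dBS} M. de Borbon, C. Spotti. Calabi--Yau metrics with conical
singularities along line arrangements. arXiv:1712.07967.

\bibitem[CGG]{CGG} B. Claudon, P. Graf, H. Guenancia. Equality in the
Miyaoka--Yau inequality and uniformization of non-positively curved klt pairs.
arXiv:2305.04074.

\bibitem[CHL]{CHL} W. Couwenberg, G. Heckman, E. Looijenga. Geometric structures
on the complement of a projective arrangement. {\it Publ. Math. IH\'ES}
{\bf 101} (2005), 69--161.

\bibitem[Da]{Da} L. Dailly. Miyaoka--Yau equality and uniformization of log Fano
pairs. arXiv:2501.05887.

\bibitem[DP]{DP} J.-P. Demailly, N. Pali. Degenerate complex Monge--Amp\`ere
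equations over compact K\"ahler manifolds. {\it Internat. J. Math.} {\bf 21}
(2010), 357--405.

\bibitem[Do]{Do} S. K. Donaldson. Anti self-dual Yang--Mills connections over
complex algebraic surfaces and stable vector bundles. {\it Proc. London Math.
Soc.} {\bf 50} (1985), 1--26.

\bibitem[EGZ]{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi. Singular
K\"ahler--Einstein metrics. {\it J. Amer. Math. Soc.} {\bf 22} (2009), 607--639.

\bibitem[GKPT]{GKPT} D. Greb, S. Kebekus, T. Peternell, B. Taji. The
Miyaoka--Yau inequality and uniformisation of canonical models.
arXiv:1511.08822.

\bibitem[GP]{GP} H. Guenancia, M. P\u aun. Conic singularities metrics with
prescribed Ricci curvature: general cone angles along normal crossing divisors.
{\it J. Differential Geom.} {\bf 103} (2016), 15--57.

\bibitem[GT]{GT} H. Guenancia, B. Taji. Orbifold stability and Miyaoka--Yau
inequality for minimal pairs. {\it Geom. Topol.} {\bf 26} (2022).
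arXiv:1611.05981.

\bibitem[IS]{IS} J. Iyer, C. Simpson. A relation between the parabolic Chern
characters of the de Rham bundles. {\it Math. Ann.} {\bf 338} (2007), 347--383.

\bibitem[JMR]{JMR} T. Jeffres, R. Mazzeo, Y. Rubinstein. K\"ahler--Einstein
metrics with edge singularities (with an appendix by C. Li and Y. Rubinstein).
{\it Ann. of Math.} {\bf 183} (2016), 95--176.

\bibitem[La]{La} A. Langer. Logarithmic orbifold Euler numbers of surfaces with
applications. {\it Proc. London Math. Soc.} {\bf 86} (2003), 358--396.

\bibitem[LP]{LP} N. Lebedeva, A. Petrunin. Local characterization of polyhedral
spaces. arXiv:1402.6670.

\bibitem[Li]{Li} C. Li. On the stability of extensions of tangent sheaves on
K\"ahler--Einstein Fano/Calabi--Yau pairs. {\it Math. Ann.} {\bf 381} (2021).
arXiv:1803.01734.

\bibitem[LX]{LX} C. Li, C. Xu. Stability of valuations and Koll\'ar components.
{\it J. Eur. Math. Soc.} {\bf 22} (2020), 2573--2627.

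\bibitem[Ma]{Ma} R. MacPherson. Chern classes for singular algebraic varieties.
{\it Ann. of Math.} {\bf 100} (1974), 423--432.

\bibitem[Mo]{Mo} T. Mochizuki. Kobayashi--Hitchin correspondence for tame
harmonic bundles and an application. {\it Ast\'erisque} {\bf 309} (2006).

\bibitem[Oh]{Oh} M. Ohtsuki. A residue formula for Chern classes associated with
logarithmic connections. {\it Tokyo J. Math.} {\bf 5} (1982), 13--21.

\bibitem[Pa]{Pa} D. Panov. Polyhedral K\"ahler manifolds. {\it Geom. Topol.}
{\bf 13} (2009), 2205--2252.

\bibitem[Pi]{Pi} H. Pinkham. Normal surface singularities with $\C^*$ action.
{\it Math. Ann.} {\bf 227} (1977), 183--193.

\bibitem[Si]{Si} C. Simpson. Constructing variations of Hodge structure using
Yang--Mills theory and applications to uniformization. {\it J. Amer. Math. Soc.}
{\bf 1} (1988), 867--918.

\bibitem[SW]{SW} J. Song, X. Wang. The greatest Ricci lower bound, conical
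Einstein metrics and the Chern number inequality. arXiv:1207.4839.

\bibitem[Ya]{Ya} S.-T. Yau. Calabi's conjecture and some new results in
algebraic geometry. {\it Proc. Nat. Acad. Sci. USA} {\bf 74} (1977), 1798--1799.

\end{thebibliography}
\end{document}
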